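\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\renewcommand{\qedsymbol}{q.e.d.}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Flat}{Flat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}

\title{Hyperfinite subfactors and minimal actions of $SU_q(N)$\\
with $q^{-2}$ a prime power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
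We realize the representation category of $SU_q(N)$ by bimodules over the hyperfinite II$_1$ factor, for every $N\ge2$ and every $q>0$ such that $q^{-2}$ is a prime power. For $N\ge3$ this gives irreducible hyperfinite subfactors, of indices $49/4,\ 169/9,\dots$, with the property (T) standard invariants of Arano and Popa--Vaes. It also gives minimal actions of $SU_q(N)$ on injective factors. Such actions were previously known only for $N=2$.
\end{abstract}

\section{Introduction}

Ever since Jones introduced the index \cite{J}, a central problem of subfactor theory has been to determine the quantum symmetries of the hyperfinite II$_1$ factor $R$. Popa classified the strongly amenable subfactors of $R$ by their standard invariants \cite{P1}. He also showed that every standard invariant comes from some subfactor \cite{P2}, and the factors can be taken to be $L(\F_\infty)$ \cite{PS}. Which non-amenable standard invariants occur in $R$ is largely unknown; see \cite[\S6.3]{P3}.

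Quantum groups are the basic test case. At roots of unity they give Wenzl's hyperfinite subfactors \cite{We}. For $0<q<1$, Woronowicz's compact quantum group $SU_q(N)$ \cite{Wo} still gives standard invariants \cite{Ba,X}, but these are not amenable, and the usual construction in $R$ produces relative commutants that are too large. In dual terms, product type actions of $SU_q(N)$ are not minimal \cite{I,T2}. Ueda obtained minimal actions on full factors by free products \cite{U1}. He asked whether compact quantum groups not of Kac type act minimally on injective factors, and if so which ones \cite[\S7]{U2}; see also Vaes \cite{V2}. For $SU_q(N)$ the two problems read as follows.

\begin{quote}
\emph{Given $N$, is there $q\in(0,1)$ such that the standard invariants of $SU_q(N)$ occur in $R$, and such that $SU_q(N)$ acts minimally on an injective factor?}
\end{quote}

For $N=2$ the fundamental representation gives the Temperley--Lieb--Jones invariant, and several positive answers are known. Ocneanu's subfactor of index $\|E_{10}\|^2$ and the examples in \cite{Sc,BC} come from commuting squares. So do Bisch's subfactor of index $9/2$ \cite{Bi} and Stojanovic's of indices $16/3$, $25/4$, $36/5$, $64/7$ \cite{St}, whose standard invariants are computed in \cite{NP}. Recently Kitamura \cite{K} realized the Temperley--Lieb--Jones invariant in $R$ at every integer index $\ge4$. He also constructed minimal actions of $SU_q(2)$ on an injective factor when $q+q^{-1}$ is an even or a negative integer, using monoidal equivalences with free quantum groups of Kac type.

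For $N\ge3$ we know of no earlier example for any $q\ne1$. This case is of a different nature, since the standard invariants have property (T) by the work of Arano \cite{A1,A2} and Popa--Vaes \cite{PV}. They were the first such invariants not built from a group with property (T), as those of \cite{BP} are.

In this paper we answer the question affirmatively for every $N$. In the three statements below, $r$ is a prime power and $q=r^{-1/2}$.

\begin{thm}[subfactors]\label{main1}
For every $N\ge2$ there is a fully faithful unitary tensor functor from $\Rep SU_q(N)$ to the category of $R$-$R$ bimodules of finite index.
\end{thm}

\begin{cor}\label{cor}
The standard invariant generated by an irreducible representation $U$ of $SU_q(N)$ is that of an irreducible hyperfinite subfactor of index $(\dim_qU)^2$. In particular, for $N\ge3$ there is an irreducible hyperfinite subfactor of index
\[
(1+r+\dots+r^{N-1})^2/r^{N-1}
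\]
whose standard invariant has property {\rm(T)}.
\end{cor}

\begin{thm}[minimal actions]\label{main2}
For every $N\ge2$, $SU_q(N)$ has a minimal action on an injective factor with separable predual, with fixed point algebra $R$.
\end{thm}

For $N=2$ the index is $(r+1)^2/r$, and $r=2,3,4,5,7$ give the values of Bisch and Stojanovic. The proof needs a field with $r$ elements. It says nothing about the remaining values of $q$ or about other Lie types.

Our method is that of Asaeda and Haagerup \cite{AH}. They attach an open string bimodule to a connection which need not be flat, so that products of connections become tensor products and bimodule maps become gauge transformations of the vertical edges. Relations between bimodules can then be established by finite dimensional linear algebra. We apply this to an infinite graph, a cone over the projective geometry of $\F_r^N$, and obtain the connections from representations of the groups $GL_n(\F_r)$. Buildings have been used before to represent $SL_N$ webs, over fields of positive characteristic, by C.~Jones \cite{Jc} and McGovern \cite{M}.

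Section 2 contains two key lemmas, one for each theorem. Section 3 extends open string bimodules to infinite graphs with a square summable Perron--Frobenius vector. We construct the connection in Section 4 and prove the main theorems in Section 5.

\section{Key lemmas}

In this section we reduce both theorems to finding a bimodule whose intertwiners satisfy four simple conditions. Here $q\in(0,1)$ is arbitrary.

Put $G=SU_q(N)$ and $[N]=q^{1-N}+q^{3-N}+\dots+q^{N-1}$. Let $V=\C^N$ have orthonormal basis $v_1,\dots,v_N$, and let $T\subset SU(N)$ be the diagonal torus. Let $\nu_q\in V^{\ot N}$ be the unit vector which is a positive multiple of
\[
\sum_{w\in S_N}(-q)^{\ell(w)}\,v_{w(1)}\ot\dots\ot v_{w(N)},
\]
where $\ell(w)$ is the number of inversions. The C$^*$-algebra $C(G)$ is universally generated by the entries of a unitary $N\times N$ matrix $u$ such that $u^{\ot N}$ fixes $\nu_q$. The intertwiners between tensor powers of $V$ are generated by $\nu_q$, and every irreducible representation of $G$ lies in some $V^{\ot n}$ \cite{Wo}.

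\subsection{Key lemma for the subfactors}

\begin{lm}\label{key1}
Let $\cD(m,n)\subset\Hom(V^{\ot m},V^{\ot n})$, $m,n\ge0$, be linear subspaces with the following properties.
\begin{enumerate}
\item[1)] They contain the identities and are closed under composition, tensor product and adjoint.
\item[2)] $\nu_q\in\cD(0,N)$.
\item[3)] All their elements commute with $T$.
\item[4)] For $0<i<N$, the projection $p_i$ onto the span of $v_1,\dots,v_i$ is not in $\cD(1,1)$.
\end{enumerate}
Then $\cD(m,n)=\Hom_G(V^{\ot m},V^{\ot n})$ for all $m,n$.
\end{lm}

\begin{proof}
We use a standard argument on quantum subgroups; compare \cite{T1}. Let $I\subset C(G)$ be the closed ideal given by the relations
\begin{equation}\label{rel}
(f\ot1)u^{\ot m}=u^{\ot n}(f\ot1),\qquad f\in\cD(m,n).
\end{equation}
By 1) and 2), $\cD$ contains all $G$-intertwiners, so its completion has conjugates. By Tannaka--Krein duality \cite{Wo}, an operator $f$ satisfies \eqref{rel} in $C(G)/I$ if and only if $f\in\cD(m,n)$. We have to show $I=0$.

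Let $\alpha\delta_k=\sqrt{1-q^{2k}}\,\delta_{k-1}$ and $\gamma\delta_k=q^k\delta_k$ on $\ell^2(\Z_{\ge0})$. Let $\pi_i$ be the representation of $C(G)$ for which $\pi_i(u)$ has the block
$\left(\begin{smallmatrix}\alpha&-q\gamma^*\\ \gamma&\alpha^*\end{smallmatrix}\right)$
in rows and columns $i,i+1$ and agrees with the identity matrix elsewhere. For $z\in T$ let $\chi_z(u)=z$. Write $\pi*\pi'=(\pi\ot\pi')\Delta$. By Soibelman's theorem \cite{So}, every irreducible representation of $C(G)$ is equivalent to one of the form
\begin{equation}\label{irr}
\pi_{i_1}*\dots*\pi_{i_k}*\chi_z .
\end{equation}

Call a representation admissible if it vanishes on $I$. Admissible representations are closed under $*$, and they include all $\chi_z$ by 3). Suppose \eqref{irr} is admissible. Then so is $\pi_{i_1}*\dots*\pi_{i_k}$. Modulo compact operators $\gamma$ is zero and $\alpha$ is the backward shift, so $C^*(\alpha,\gamma)$ has a character with $\alpha\mapsto1$, $\gamma\mapsto0$. Applying it to all tensor factors but one, we see that each $\pi_{i_l}$ is admissible.

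Suppose some $\pi_i$ is not admissible. Then it occurs in no admissible product \eqref{irr}. Since $p_i$ commutes with $\chi_z(u)$ and with $\pi_j(u)$ for $j\ne i$, it commutes with $u$ in every irreducible representation of $C(G)/I$. Hence $p_i\in\cD(1,1)$, contrary to 4). So all $\pi_i$ are admissible, hence all irreducible representations are, and $I=0$.
\end{proof}

\subsection{Key lemma for the minimal actions}

An action of $G$ on a von Neumann algebra $M$ is \emph{minimal} if $(M^G)'\cap M=\C$ and every irreducible representation of $G$ occurs in $M$. The next lemma assembles known facts.

\begin{lm}\label{key2}
Suppose $F$ is a fully faithful unitary tensor functor from $\Rep G$ to the $R$-$R$ bimodules of finite index. Then $G$ acts minimally on an injective factor $M$ with separable predual, and $M^G=R$.
\end{lm}

\begin{proof}
Taking bounded vectors, we regard $F$ as a unitary tensor functor into the C$^*$-correspondences over $R$. By \cite{N}, any such functor is the spectral functor of an action of $G$ on a C$^*$-algebra $B$ with $B^G=R$. The trace of $R$, composed with the averaging map $B\to R$, is an invariant state. So the action extends to the von Neumann algebra $M$ generated by $B$ in the GNS representation, and averaging is a faithful normal expectation onto $M^G=R$. The spectral decomposition gives
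\[
{}_RL^2(M)_R\cong\bigoplus_{U\ \mathrm{irreducible}}F(U)^{\oplus\dim U}.
\]
Every $U$ occurs, and the space is separable. Since $F$ is fully faithful, the trivial bimodule has multiplicity one. Hence $R'\cap M=\C$ and the action is minimal.

The crossed product $M\rtimes G$ by a minimal action is a factor \cite[Proposition 6.2]{V1}. Its corner by the projection of the trivial representation is isomorphic to $M^G=R$, so it is injective. The fixed point algebra of the dual action on it is $M$ \cite{V1}. Since $G$ is coamenable, its dual has an invariant mean \cite[\S2.7]{NT}. Averaging the dual action with this mean gives a norm one projection of $M\rtimes G$ onto $M$. Hence $M$ is injective.
\end{proof}

\section{Open string bimodules on infinite graphs}

To use Lemma \ref{key1} we need bimodules whose intertwiners can be computed. In this section we adapt the construction of \cite[\S3]{AH} and Ocneanu's compactness argument \cite[\S11.4]{EK} to infinite graphs. Commuting squares on infinite graphs were studied earlier in \cite{Sc,NP}.

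\begin{defi}
Let $\Omega$ be a countably infinite set. A \emph{graph} on $\Omega$ is a family $K=(K_{xy})_{x,y\in\Omega}$ of finite dimensional Hilbert spaces such that the matrix $|K|=(\dim K_{xy})$ has bounded row sums and bounded column sums. The product of graphs is
\[
(KK')_{xz}=\bigoplus_yK_{xy}\ot K'_{yz},
\]
with unit $\one$. A \emph{morphism} $f:K\to K'$ is a uniformly bounded family of linear maps $f_{xy}:K_{xy}\to K'_{xy}$. We write $f(x)=\bigoplus_yf_{xy}$.
\end{defi}

One thinks of $K_{xy}$ as the span of the edges from $x$ to $y$. The matrix $|K|$ is a bounded operator on $\ell^2(\Omega)$. Morphisms have the obvious adjoints and tensor products.

\begin{defi}
A \emph{connection} with vertical graph $X$ and horizontal graph $Z$ is a unitary morphism $c:XZ\to ZX$. Its powers $c_n:X^nZ\to ZX^n$ are given by $c_0=1$, $c_1=c$ and $c_{m+n}=(c_m\ot1)(1\ot c_n)$. A morphism $f:X^m\to X^n$ is \emph{flat} if
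\[
c_n(f\ot1_Z)=(1_Z\ot f)c_m .
\]
We write $\Flat(m,n)$ for the space of flat morphisms.
\end{defi}

Flat morphisms are closed under composition, tensor product and adjoint. We do not assume biunitarity, because in our application the conjugate bimodule will be supplied by a flat morphism.

\begin{thm}\label{open}
Let $c:XZ\to ZX$ be a connection, and let $\phi\in\ell^2(\Omega)$ be strictly positive. Suppose that
\begin{enumerate}
\item[a)] $|X|\phi=\delta\phi$ and $|Z|\phi=|Z|^t\phi=\beta\phi$ for some $\delta,\beta>0$;
\item[b)] $Z=\one\oplus Y$ and $c=1_X\oplus c'$ for a connection $c':XY\to YX$;
\item[c)] $Z$ is connected when orientations are ignored.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item[1)] $\Flat(0,0)=\C$, and a flat morphism $f$ with $f(x)=0$ for one vertex $x$ is zero.
\item[2)] There are an $R$-$R$ bimodule $\cH$ and linear isomorphisms
\[
\Flat(m,n)\cong\Hom_{R\text{-}R}(\cH^{\ot_Rm},\cH^{\ot_Rn})
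\]
which preserve composition, tensor product and adjoint.
\end{enumerate}
\end{thm}

\begin{proof}
The stochastic matrix $P_{xy}=|Z|_{xy}\phi(y)/(\beta\phi(x))$ has the finite, strictly positive invariant measure $\phi^2$. So every state is recurrent, and by c) the chain is irreducible. It is aperiodic by b).

If $f$ is flat and $f(x)=0$, then $(1_Z\ot f)(x)=0$, so $f(y)=0$ whenever $Z_{xy}\ne0$. Irreducibility gives $f=0$. Applying this to $f-f(x)1$ for $f\in\Flat(0,0)$, we obtain 1).

Fix $o\in\Omega$ and normalize $\phi(o)=1$. The convergence theorem for Markov chains gives
\begin{equation}\label{conv}
\sum_x\bigl|P^k_{ox}-\phi(x)^2/\|\phi\|^2\bigr|\longrightarrow0 .
\end{equation}
The finite sets $\Omega_k=\{x:P^k_{ox}>0\}$ increase to $\Omega$.

\emph{The bimodules.} Consider the spaces of open strings
\[
M_k(m,n)=\bigoplus_y\Hom\bigl((Z^kX^m)_{oy},(Z^kX^n)_{oy}\bigr).
\]
On $M_k(n,n)$ put $\tau(a)=\beta^{-k}\sum_y\phi(y)\Tr(a_y)$, so that $\tau(1)=\delta^n$. Embed $M_k(m,n)$ in $M_{k+1}(m,n)$ by
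\[
\xi\longmapsto(1\ot c_n)(\xi\ot1_Z)(1\ot c_m)^* .
\]
These maps preserve products, adjoints and, by a), the trace. For fixed $n_0$ the algebras $\bigoplus_{m,n\le n_0}M_k(m,n)$ thus form an increasing sequence of finite dimensional C$^*$-algebras with a faithful finite trace. Let $\mathcal L$ be the von Neumann algebra which they generate in the GNS representation. Its corners $M(m,n)$ do not depend on $n_0$. Put $A=M(0,0)$.

The map $a\mapsto a\ot1_{X^n}$ commutes with the embeddings and multiplies $\tau$ by $\delta^n$. So it extends to a normal map $M(m,m')\to M(m+n,m'+n)$. Let $\cH_n$ be the $L^2$-completion of $M(0,n)$. It is an $A$-$A$ bimodule by $a\cdot\xi\cdot b=(a\ot1)\xi b$.

Let $z_k\in M_k(n,n)$ be the unit of the summands with $y\in\Omega_k$. It is a finite sum $\sum_i\xi_i\xi_i^*$ with $\xi_i\in M_k(0,n)$, and
\[
\tau(1-z_k)=\sum_xP^k_{ox}\sum_{y\notin\Omega_k}|X^n|_{xy}\frac{\phi(y)}{\phi(x)} .
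\]
The inner sum is at most $\delta^n$, and for each $x$ it is eventually zero. By \eqref{conv}, $z_k\to1$ strongly. This has two consequences.

First, $1_A$ has central support $1$ in $\mathcal L$. Hence every bounded right $A$-module map $\cH_m\to\cH_n$ is left multiplication by a unique element of $M(m,n)$.

Second, $\xi\ot\eta\mapsto(\xi\ot1_{X^n})\eta$ defines a unitary bimodule map $\cH_m\ot_A\cH_n\to\cH_{m+n}$. It is isometric by the definition of the relative tensor product. Its range contains $(z_k\ot1)\zeta=\sum_i(\xi_i\ot1)(\xi_i^*\ot1)\zeta$ for every $\zeta\in M(0,m+n)$, where now $z_k\in M_k(m,m)$, so it is onto. These unitaries are associative, and they identify $\cH_n$ with the $n$-th tensor power of $\cH=\cH_1$.

\emph{The intertwiners.} For $f\in\Flat(m,n)$, the element $\hat f=1_{Z^k}\ot f$ of $M(m,n)$ is independent of $k$, so it commutes with $A$. The map $f\mapsto\hat f$ is injective and preserves composition and adjoint. It preserves tensor products because
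\[
(\hat f\xi\ot1)\,\hat g\eta=(1\ot f\ot g)(\xi\ot1)\eta .
\]

Conversely, let $\xi\in M(m,n)$ commute with $A$, and let $\xi_k\in M_k(m,n)$ be its trace preserving conditional expectation. Then $\xi_k$ commutes with $M_k(0,0)=\bigoplus_{x\in\Omega_k}\End((Z^k)_{ox})$. Hence $\xi_k=1_{Z^k}\ot f_k$ for a morphism $f_k:X^m\to X^n$ with $\|f_k\|\le\|\xi\|$, where we take $f_k(x)=0$ for $x\notin\Omega_k$.

For a morphism $g$ write $|g|_x^2=\sum_y\Tr(g_{xy}^*g_{xy})\phi(y)/\phi(x)$, and put
\[
g_k=1_Z\ot f_{k+1}-c_n(f_k\ot1_Z)c_m^* .
\]
Then
\[
\|\xi_{k+1}-\xi_k\|_2^2=\beta^{-1}\sum_xP^k_{ox}\,|g_k|_x^2 .
\]
The left side tends to $0$, so by \eqref{conv} we have $g_k(x)\to0$ for every $x$. Choose a subsequence along which $f_k\to f$ and $f_{k+1}\to f'$ entrywise. Then $1_Z\ot f'=c_n(f\ot1_Z)c_m^*$. On the summand $\one$ of $Z$ this reads $f'=f$, by b). So $f$ is flat.

Along the same subsequence,
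\[
\|\xi_k-\hat f\|_2^2=\sum_xP^k_{ox}\,|f_k-f|_x^2\longrightarrow0,
\]
by \eqref{conv} and the bound $|f_k-f|_x^2\le4\delta^m\|\xi\|^2$. Therefore $\xi=\hat f$.

In particular the center of $A$ is $\Flat(0,0)=\C$. The factor $A$ is finite and hyperfinite, and it is infinite dimensional since $|\Omega_k|\to\infty$. So $A\cong R$.
\end{proof}

\section{Connections over a finite field}

In this section we construct the data for Theorem \ref{open}. From now on $\F$ is a field with $r$ elements, $q=r^{-1/2}$, and $\psi$ is a nontrivial additive character of $\F$. The number of lines in $\F^N$ is
\[
\kappa=1+r+\dots+r^{N-1}=q^{1-N}[N].
\]

\subsection{The vertices and their weights}

A \emph{filtration} is an increasing sequence $L=(L_a)_{a\in\Z}$ of subspaces of $\F^N$, equal to $0$ for $a\ll0$ and to $\F^N$ for $a\gg0$. Its shift is $(sL)_a=L_{a+1}$. Let $\Omega$ be the set of filtrations modulo shifts.

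A basis $b=(b_1,\dots,b_N)$ of $\F^N$ and $\la\in\Z^N$ give the filtration
\[
L^b(\la)_a=\operatorname{span}\{b_i:\la_i+a\ge0\}.
\]
The shift adds $(1,\dots,1)$ to $\la$. We write $\ep_i$ for the standard basis of $\Z^N$. Every filtration has this form for some $b$ and a unique $\la$ with $\la_1\le\dots\le\la_N$, called its type. Put
\[
\deg L=\sum_i\la_i,\qquad\phi(L)=q^{\sum_{i<j}|\la_i-\la_j|}.
\]
Then $\phi$ is a function on $\Omega$. There are at most $\kappa^N$ filtrations of each type, and $\phi(L)\le q^{\la_N-\la_1}$. Hence $\phi\in\ell^2(\Omega)$.

By a \emph{graded module} we mean a finite dimensional graded $\F$-space $Q=\bigoplus_aQ_a$ with a linear map $t$ such that $tQ_a\subset Q_{a+1}$. Submodules are graded and $t$-invariant. Write $L\subset L'$ if $L_a\subset L'_a$ for all $a$. In that case
\[
L'/L=\bigoplus_aL'_a/L_a
\]
is a graded module of dimension $\deg L'-\deg L$, with $t$ induced by the inclusions $L'_a\subset L'_{a+1}$. Its submodules correspond to the filtrations between $L$ and $L'$. Moreover,
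\begin{equation}\label{tzero}
t=0\text{ on }L'/L\quad\Longleftrightarrow\quad L'\subset sL .
\end{equation}

A \emph{step} is an inclusion $L\subset L'$ with $\dim L'/L=1$. Its degree is the degree in which $L'/L$ lives. By \eqref{tzero}, the steps starting at $L$ correspond to the homogeneous lines of $sL/L$. The steps ending at $L$ correspond to the graded hyperplanes of $L/s^{-1}L$. So there are at most $\kappa$ of each kind. Every inclusion is a chain of steps, because a line in the top degree of a graded module is a submodule.

A step $L\subset L'$ of degree $a$ raises one entry of the type from $-a-1$ to $-a$. The number of entries larger than $-a-1$ before the step is $h=\dim L_a=\dim(sL/L)_{<a}$. Therefore
\begin{equation}\label{ratio}
\phi(L')/\phi(L)=q^{N-1-2h}.
\end{equation}

\subsection{Graphs from representations of $GL_n(\F)$}

We regard a finite dimensional unitary representation $\pi$ of $GL_n(\F)$ as a functor $Q\mapsto\pi(Q)$ on $n$-dimensional $\F$-spaces and their isomorphisms, and we call $n$ its rank. Parabolic induction is the associative product
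\[
(\pi\rho)(Q)=\bigoplus_{A\subset Q}\pi(A)\ot\rho(Q/A),
\]
where $A$ runs over the subspaces whose dimension is the rank of $\pi$.

For a graded module $Q$, let $U_Q$ be the group of maps $1+x$ with $xQ_a\subset Q_{<a}$ for all $a$. The formula $\psi_Q(1+x)=\psi(\Tr(tx))$ defines a character of $U_Q$, since $txy$ lowers degrees whenever $x$ and $y$ do. Put
\[
W_Q(\pi)=\{\xi\in\pi(Q):g\xi=\psi_Q(g)\xi\text{ for all }g\in U_Q\}.
\]
These are degenerate Whittaker spaces, and the next lemma is a Mackey computation of a kind familiar for them \cite{Z,AT}. We need it in a unitary and associative form. For graded spaces $A,B$ let
\[
n(A,B)=r^{\sum_{a>a'}\dim A_a\,\dim B_{a'}}
\]
be the number of linear maps $A\to B$ which strictly lower degrees.

\begin{lm}\label{mackey}
The map $\xi\mapsto\bigl(n(A,Q/A)^{1/2}\,\xi_A\bigr)_A$ is a unitary
\[
W_Q(\pi\rho)\longrightarrow\bigoplus_{A\ \mathrm{submodule}}W_A(\pi)\ot W_{Q/A}(\rho).
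\]
These unitaries are natural in $\pi,\rho$ and compatible with associativity.
\end{lm}

\begin{proof}
For a subspace $A'\subset Q$, let $A$ be the graded subspace whose part of degree $a$ is the image of $A'\cap Q_{\le a}$ in $Q_a$. It depends only on the $U_Q$-orbit of $A'$. Lifting a homogeneous basis of $A$ to $A'$, we get an element of $U_Q$ which carries $A$ to $A'$. So each orbit contains exactly one graded subspace $A$.

Choose a graded complement $B\cong Q/A$. The stabilizer $S$ of $A$ consists of those $1+x$ for which the block $A\to B$ of $x$ vanishes. Hence the orbit has $n(A,B)$ elements. Vectors $\xi\in W_Q(\pi\rho)$ supported on this orbit correspond to vectors $\xi_A\in\pi(A)\ot\rho(Q/A)$ on which $S$ acts by $\psi_Q$, and $\|\xi\|^2=n(A,B)\|\xi_A\|^2$.

The elements $1+x\in S$ for which $x$ has only a block $B\to A$ act trivially on $\pi(A)\ot\rho(Q/A)$. The character $\psi_Q$ is trivial on all of them exactly when the block $A\to B$ of $t$ vanishes. So $\xi_A=0$ unless $A$ is a submodule. If $A$ is a submodule, then $S$ acts through its quotient $U_A\times U_{Q/A}$, and $\psi_Q|_S=\psi_A\psi_{Q/A}$. The condition on $\xi_A$ then says that $\xi_A\in W_A(\pi)\ot W_{Q/A}(\rho)$.

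Naturality is clear. For two nested submodules with successive quotients $A,B,C$, both ways of bracketing multiply the corresponding component by $\bigl(n(A,B)n(A,C)n(B,C)\bigr)^{1/2}$.
\end{proof}

Let $\pi$ have rank $n$, let $x,y\in\Omega$, and choose $L\in x$. At most one $L'\in y$ satisfies $L\subset L'$ and $\dim L'/L=n$. Put
\[
\Phi(\pi)_{xy}=W_{L'/L}(\pi)
\]
if it exists, and $\Phi(\pi)_{xy}=0$ otherwise. The choice of $L$ does not matter, since $sL'/sL$ is $L'/L$ with the degrees shifted. The row and column sums are at most $\kappa^n\dim\pi$, so $\Phi(\pi)$ is a graph. Intertwiners restrict to morphisms, compatibly with adjoints. By Lemma \ref{mackey}, \emph{$\Phi$ is a unitary tensor functor}, and we identify $\Phi(\pi\rho)$ with $\Phi(\pi)\Phi(\rho)$.

\subsection{The vertical graph}

Let $\iota$ be the trivial representation of rank $1$, and put $X=\Phi(\iota)$. The edges of $X$ are the steps. The graph is connected, because $L^b(\la)$ is joined to $L^b(\la+\ep_i)$ and $L^b(0)$ is independent of $b$. For $N=2$ it is the star with $r+1$ infinite legs.

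The space $\iota^n(Q)$ consists of the functions on the complete flags of $Q$. The graph $X^n$ has an orthonormal basis of chains of $n$ steps. For a chain whose steps have degrees $a_1,\dots,a_n$, put
\[
\inv=\#\{k<l:a_k>a_l\}.
\]
By Lemma \ref{mackey}, the coordinate of $\xi\in W_Q(\iota^n)$ at a chain is $r^{\inv/2}$ times the value of $\xi$ at the corresponding flag.

The nonzero constant functions lie in $W_Q(\iota^n)$ exactly when $t=0$ on $Q$. In that case the positive constant function of norm one is
\[
\omega_Q=F_n^{-1/2}\sum_{\text{chains}}r^{\inv/2}\cdot\text{chain},
\]
where $F_n$ is the number of complete flags in $\F^n$.

Let $e\in\End(X^2)$ be the image under $\Phi$ of the projection of $\iota^2$ onto the constants. On the chains from $L$ to $L''$, it is the projection onto $\omega_{L''/L}$ if $t=0$ on $L''/L$, and it is zero otherwise. Let $e_k\in\End(X^n)$ be $e$ acting in positions $k,k+1$. Define an isometry $\nu:\one\to X^N$ by
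\[
\nu(L)=(-1)^{(N-1)\deg L}\,\omega_{sL/L}.
\]
The sign is shift invariant because $N(N-1)$ is even.

Any two complete flags are linked by changing one subspace at a time. So the vectors fixed by all the $e_k$ are the constant functions. For $\dim L'/L=N$, \eqref{tzero} shows that nonzero ones occur only when $L'=sL$. Hence
\begin{equation}\label{inf}
\nu\nu^*=e_1\wedge\dots\wedge e_{N-1}.
\end{equation}

An element $f\in\End(X)$ is a bounded function on the edges. We put $f_{xy}=0$ if there is no edge from $x$ to $y$.

\begin{lm}\label{zigzag}
We have $(\nu^*\ot1_X)(1_X\ot\nu)=(-1)^{N-1}[N]^{-1}1_X$. For $f\in\End(X)$,
\[
\bigl(\nu^*(f\ot1)\nu\bigr)(x)=\sum_y\frac{f_{xy}\,\phi(y)}{[N]\,\phi(x)},\qquad
\bigl(\nu^*(1\ot f)\nu\bigr)(y)=\sum_x\frac{f_{xy}\,\phi(x)}{[N]\,\phi(y)} .
\]
In particular $|X|\phi=|X|^t\phi=[N]\phi$.
\end{lm}

\begin{proof}
Let $L\subset L'$ be a step of degree $a$. Then $L\subset L'\subset sL\subset sL'$, and the last step has degree $a-1$. Put $B=sL/L'$. With $h$ as in \eqref{ratio}, we have $\dim B_{<a}=h$ and $\dim B_{>a-1}=N-1-h$.

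Since $F_N=\kappa F_{N-1}$, the part of $\omega_{sL/L}$ on chains beginning with $L\subset L'$, and the part of $\omega_{sL'/L'}$ on chains ending with $sL\subset sL'$, are respectively
\[
(r^h/\kappa)^{1/2}\,(L\subset L')\ot\omega_B,\qquad
(r^{N-1-h}/\kappa)^{1/2}\,\omega_B\ot(sL\subset sL').
\]
By \eqref{ratio}, the squares of the two coefficients are $\phi(L')/([N]\phi(L))$ and $\phi(L)/([N]\phi(L'))$. This gives the formulas for $f$, and $f=1$ gives the last assertion.

The value of $(\nu^*\ot1)(1\ot\nu)$ on the edge $L\subset L'$ is the product $[N]^{-1}$ of the two coefficients, times the sign $(-1)^{(N-1)(\deg L+\deg L')}=(-1)^{N-1}$.
\end{proof}

\subsection{The horizontal graph and the connection}

An irreducible representation $\sigma$ of $GL_d(\F)$ is \emph{cuspidal} if it has no nonzero vector fixed by the unipotent radical of a proper parabolic subgroup. We use two classical facts \cite{Gr,Ge,Z}. Cuspidal representations exist for every $d$ and every $\F$. Each of them contains every nondegenerate character of the upper unitriangular group exactly once. The second fact means that
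\begin{equation}\label{generic}
\dim W_Q(\sigma)=1\quad\text{if $t$ has a single Jordan block on $Q$.}
\end{equation}

The operator in the next lemma is a normalized case of the braiding of Joyal and Street \cite{JS}.

\begin{lm}\label{exchange}
Let $\sigma$ be cuspidal of rank $d\ge2$. There is a connection $X\Phi(\sigma)\to\Phi(\sigma)X$ for which $e$ is flat.
\end{lm}

\begin{proof}
Let $\dim Q=d+1$. Then $(\iota\sigma)(Q)=\bigoplus_l\sigma(Q/l)$ and $(\sigma\iota)(Q)=\bigoplus_H\sigma(H)$, where $l$ runs over lines and $H$ over hyperplanes. If $l\not\subset H$, the projection along $l$ identifies $Q/l$ with $H$. Using this identification, define an intertwiner $\theta:\iota\sigma\to\sigma\iota$ by
\[
(\theta\xi)_H=r^{-d/2}\sum_{l\not\subset H}\xi_l .
\]

A line has $r^d$ complements, so the diagonal blocks of $\theta^*\theta$ are identities. Let $l\ne l'$, and consider the maps $1+x$ with $x\in\Hom(Q/(l+l'),l)$. They fix $l$ and $l'$ and act trivially on $Q/l$. On $Q/l'$ they induce the unipotent radical of the stabilizer of the line $(l+l')/l'$, which is a proper parabolic subgroup since $d\ge2$. As $\theta^*\theta$ commutes with these maps, its block $\sigma(Q/l)\to\sigma(Q/l')$ takes values in the vectors fixed by that radical. So the block is zero. Thus $\theta$ is an isometry between spaces of equal dimension, that is, a unitary.

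Next consider $\theta_2=(\theta\ot1)(1\ot\theta):\iota^2\sigma\to\sigma\iota^2$ on a space $Q$ of dimension $d+2$. Its block from a flag $l\subset A$, with $\dim A=2$, to a flag $H\subset H'$, with $\dim H=d$, is nonzero exactly when $H'=H\oplus l$ and $A\not\subset H'$. Equivalently, $Q=A\oplus H$ and $H'=H+l$. The block is then $r^{-d}$ times the identification $\sigma(Q/A)\cong\sigma(H)$. So $\theta_2$ is $r^{-d}$ times the sum, over all decompositions $Q=A\oplus H$, of the maps
\[
\iota^2(A)\ot\sigma(Q/A)\longrightarrow\sigma(H)\ot\iota^2(Q/H)
\]
induced by $A\cong Q/H$ and $Q/A\cong H$. Each of them intertwines the projections of $\iota^2$ onto the constants. Hence $\Phi(\theta)$ is the required connection.
\end{proof}

Choose cuspidal representations $\sigma_2,\sigma_3$ of ranks $2,3$, and put
\[
Y_d=\Phi(\sigma_d),\qquad Z=\one\oplus Y_2\oplus Y_3 .
\]

\begin{lm}\label{connection}
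There is a connection $c:XZ\to ZX$, equal to $1_X$ on the first summand and preserving the other two, for which both $e$ and $\nu$ are flat. It satisfies the hypotheses of Theorem \ref{open}.
\end{lm}

\begin{proof}
Let $Y$ be $Y_2$ or $Y_3$, and let $\tilde c:XY\to YX$ be the connection of Lemma \ref{exchange}. The unitary $\tilde c_N$ carries $e_k\ot1_Y$ to $1_Y\ot e_k$. By \eqref{inf} it carries $\nu\nu^*\ot1_Y$ to $1_Y\ot\nu\nu^*$. So
\[
\tilde c_N(\nu\ot1_Y)=(1_Y\ot\nu)\zeta
\]
for a unitary $\zeta\in\End(Y)$. It follows that
\begin{align*}
\tilde c_{N+1}(\nu\ot1_X\ot1_Y)&=(1_Y\ot\nu\ot1_X)(\zeta\ot1_X)\,\tilde c,\\
\tilde c_{N+1}(1_X\ot\nu\ot1_Y)&=(1_Y\ot1_X\ot\nu)\,\tilde c\,(1_X\ot\zeta).
\end{align*}
Multiply the adjoint of the first equation by the second, and cancel the nonzero scalar $(\nu^*\ot1)(1\ot\nu)$ of Lemma \ref{zigzag}. This gives $(\zeta\ot1)\tilde c=\tilde c(1\ot\zeta)$.

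Apply one fixed branch of the $N$-th root to all entries of $\zeta^*$. We get a unitary $z\in\End(Y)$ with $z^N=\zeta^*$ and $(z\ot1)\tilde c=\tilde c(1\ot z)$. On $XY$ define $c=\tilde c(1\ot z)$. Then $c_n=\tilde c_n(1\ot z^n)$, so $e$ and $\nu$ are both flat. Hypothesis b) holds by construction.

The module $L^b(\la+d\ep_j)/L^b(\la)$ is a single Jordan block. By \eqref{generic}, $Z$ has an edge from $L^b(\la)$ to $L^b(\la+d\ep_j)$ for $d=2,3$ and all $b,\la,j$. The vectors $2\ep_j,3\ep_j$ generate $\Z^N$, so c) holds.

It remains to check a) for $Z$. For real $\eta\in\ell^2(\Omega)$, Lemma \ref{zigzag} gives
\[
\sum_{x,y}|X|_{xy}\,\phi(x)\phi(y)\Bigl(\frac{\eta(x)}{\phi(x)}-\frac{\eta(y)}{\phi(y)}\Bigr)^2
=2[N]\|\eta\|^2-2\langle|X|\eta,\eta\rangle .
\]
Since $X$ is connected, any real $\ell^2$ eigenvector of $|X|$ or $|X|^t$ with eigenvalue $[N]$ is therefore a multiple of $\phi$. The existence of $c$ shows that $|X||Z|=|Z||X|$. So $|Z|\phi$ and $|Z|^t\phi$ are such eigenvectors. The two multiples agree, because $\langle|Z|\phi,\phi\rangle=\langle\phi,|Z|^t\phi\rangle$.
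\end{proof}

\section{Main theorems for $q^{-2}$ a prime power}

In this section we determine the flat morphisms of the connection $c$ of Lemma \ref{connection}, and deduce the main theorems.

\begin{thm}\label{flat}
There are linear isomorphisms
\[
\Flat(m,n)\cong\Hom_{SU_q(N)}(V^{\ot m},V^{\ot n})
\]
which preserve composition, tensor product and adjoint.
\end{thm}

We evaluate flat morphisms far from the apex of the cone, where $X$ looks like the weight lattice. This is a higher rank version of the use of long unbranched segments in \cite[Theorem 6.3]{NP}.

Fix a basis $b$, and write $\la$ for the vertex $L^b(\la)$. Call $\la$ \emph{$k$-deep} if $\la_{i+1}-\la_i>k$ for all $i$. If $\la$ is $0$-deep and $L=L^b(\la)$, the homogeneous parts of $sL/L$ have dimension at most one. So the edges of $X$ starting at $\la$ are exactly the edges $\la\to\la+\ep_i$, of degree $-\la_i-1$. We identify the $i$-th of them with
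\[
g_i(\la)\,v_i,\qquad g_i(\la)=(-1)^{\sum_{j>i}(\la_j-\la_i)} .
\]
The sign is shift invariant.

For $n$-deep $\la$, this identifies $\bigoplus_y(X^n)_{\la y}$ with $V^{\ot n}$. The decomposition according to the end point $y$ becomes the decomposition into weight spaces of $T$. Thus a morphism $f:X^m\to X^n$ has a value
\[
f(\la)\in\Hom_T(V^{\ot m},V^{\ot n})
\]
at all sufficiently deep $\la$. If $\xi$ has weight $\mu$, then
\begin{equation}\label{tensor}
(f\ot f')(\la)(\xi\ot\eta)=f(\la)\xi\ot f'(\la+\mu)\eta .
\end{equation}

By Lemma \ref{key1}, applied to $\cD(m,n)=\Gamma(\Flat(m,n))$, Theorem \ref{flat} is a consequence of the following proposition.

\begin{prop}
\leavevmode
\begin{enumerate}
\item[1)] For all sufficiently deep $\la$ we have $\nu(\la)=\nu_q$, and $e(\la)$ is the projection onto the span of the vectors $v_i\ot v_j-q\,v_j\ot v_i$, $i<j$.
\item[2)] If $f$ is flat, then $f(\la)$ takes one value $\Gamma(f)$ at all sufficiently deep $\la$. The map $\Gamma$ is injective and preserves composition, tensor product and adjoint.
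\item[3)] There is no flat $f$ with $\Gamma(f)=p_i$, $0<i<N$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with 1). The chains from $\la$ to its shift add $\ep_{w(1)},\dots,\ep_{w(N)}$ in turn, for $w\in S_N$. The degrees $-\la_i-1$ decrease with $i$, so $\inv=\binom N2-\ell(w)$. Hence $r^{\inv/2}$ is proportional to $q^{\ell(w)}$. The product of the signs $g_i$ along the chain is
\[
(-1)^{\ell(w)+\sum_{i<j}(\la_j-\la_i)}=(-1)^{\ell(w)}(-1)^{(N-1)\sum_i\la_i}.
\]
The second factor cancels the sign in the definition of $\nu$. So $\nu(\la)=\nu_q$.

Between $\la$ and $\la+2\ep_i$ we have $t\ne0$, so $e(\la)$ kills $v_i\ot v_i$. Between $\la$ and $\la+\ep_i+\ep_j$, with $i<j$, we have $t=0$. The chain which adds $\ep_i$ first has $\inv=1$, and the other has $\inv=0$. Also $g_j(\la+\ep_i)=g_j(\la)$ and $g_i(\la+\ep_j)=-g_i(\la)$. So the vector $\omega$ is proportional to $r^{1/2}v_i\ot v_j-v_j\ot v_i$. This proves 1).

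For 2), we first find the edges of $Y_d$, $d=2,3$, starting at a $3$-deep $\la$. Their end points have the form $\la+\mu$, where $\mu_i\ge0$ and $\sum_i\mu_i=d$. The module $Q=L^b(\la+\mu)/L^b(\la)$ has a Jordan block in degrees $-\la_i-\mu_i,\dots,-\la_i-1$ for each $i$ with $\mu_i>0$, and these intervals are disjoint.

Suppose there are at least two blocks, and let $a$ be the top degree of the lowest one. Then $tQ_a=0$. So $\psi_Q$ is trivial on $1+\Hom(Q_{>a},Q_{\le a})$, which is the unipotent radical of a proper parabolic subgroup. Hence $W_Q(\sigma_d)=0$. With \eqref{generic}, this shows that $Y_d$ has exactly one edge $\la\to\la+d\ep_j$ for each $j$, and no other edge starting at $\la$.

Since $d\ge2$, the vector $\ep_i+d\ep_j$ determines $i$ and $j$. So at sufficiently deep vertices, $c$ sends the path ``$\ep_i$, then $d\ep_j$'' to the path ``$d\ep_j$, then $\ep_i$'', up to a phase. Let $\la$ be $(n+3)$-deep, fix $d$ and $j$, and choose unit vectors $\eta_\la\in(Y_d)_{\la,\la+d\ep_j}$ at all the vertices involved. Iterating, we get
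\[
c_n(\xi\ot\eta_{\la+\mu})=\eta_\la\ot D\xi\qquad(\xi\in V^{\ot n}\text{ of weight }\mu),
\]
where $D$ is a unitary which is diagonal in the basis of words $v_{i_1}\ot\dots\ot v_{i_n}$. For $f\in\Flat(n,n)$, flatness gives
\[
f(\la+d\ep_j)\,D=D\,f(\la).
\]

Take $f=e_k$. By 1) its value is constant, so $D$ commutes with it. This value has a nonzero matrix entry between any two words which differ by exchanging distinct letters in positions $k,k+1$. Hence $D$ is a scalar on each weight space. For arbitrary $f\in\Flat(n,n)$ we conclude that $f(\la+d\ep_j)=f(\la)$. If both $\la$ and $\la+\ep_j$ are $(n+3)$-deep, then
\[
f(\la)=f(\la+3\ep_j)=f(\la+\ep_j),
\]
using $d=3$ for the first equality and $d=2$ for the second.

The vertex $\la$ depends only on the gaps $\la_{i+1}-\la_i$. Adding $\ep_N,\ep_{N-1},\dots,\ep_{i+1}$ in this order raises the $i$-th gap by one, leaves the other gaps unchanged, and passes only through $(n+3)$-deep points. So $f(\la)$ is constant on the $(n+3)$-deep points.

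Now let $f\in\Flat(m,n)$. By considering $\deg$ modulo $N$, we see that $f=0$ unless $N$ divides $n-m$. If $n=m+kN$ with $k\ge0$, put $v=1_{X^m}\ot\nu^{\ot k}$. This is a flat isometry with constant value, and $f=(fv^*)v$ with $fv^*\in\Flat(n,n)$. So $f$ has a constant value. The case $n<m$ follows by taking adjoints.

The map $\Gamma$ clearly preserves composition and adjoint. It preserves tensor products by \eqref{tensor}, and it is injective by Theorem \ref{open}, 1). This proves 2).

Finally we check 3). Let $f\in\Flat(1,1)$. Then $\nu^*(f\ot1)\nu$ and $\nu^*(1\ot f)\nu$ lie in $\Flat(0,0)$, so they are scalars $t_1$ and $t_2$. Multiply the two formulas of Lemma \ref{zigzag} by $\phi^2$ and sum over $\Omega$. The sums converge absolutely because $\phi\in\ell^2(\Omega)$, and we get
\[
t_1\|\phi\|^2=[N]^{-1}\sum_{x,y}f_{xy}\,\phi(x)\phi(y)=t_2\|\phi\|^2 .
\]
So $t_1=t_2$. On the other hand, if $\Gamma(f)=p_i$, then
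\[
t_1=\nu_q^*(p_i\ot1)\nu_q=\frac{\sum_{j\le i}q^{2(j-1)}}{\sum_{j\le N}q^{2(j-1)}},\qquad
t_2=\nu_q^*(1\ot p_i)\nu_q=\frac{\sum_{j\le i}q^{2(N-j)}}{\sum_{j\le N}q^{2(j-1)}} .
\]
Thus $t_2=q^{2(N-i)}t_1\ne t_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2} and Corollary \ref{cor}]
By Lemma \ref{connection} and Theorems \ref{open} and \ref{flat}, the assignment $V^{\ot n}\mapsto\cH^{\ot_Rn}$ is a fully faithful unitary tensor functor on the tensor powers of $V$. Passing to subobjects and direct sums, it extends to such a functor $F$ on $\Rep SU_q(N)$. Each $F(U)$ has a conjugate, so it has finite index. This proves Theorem \ref{main1}, and Theorem \ref{main2} follows from Lemma \ref{key2}.

For irreducible $U$, the bimodule $F(U)$ is irreducible with intrinsic dimension $\dim_qU$. So the left action of $R$, inside the commutant of the right action, is an irreducible hyperfinite subfactor of index $(\dim_qU)^2$. Its standard invariant consists of the endomorphism algebras of the alternating tensor powers of $F(U)$ and $F(\bar U)$. Hence it is the standard invariant generated by $U$.

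For $U=V$ the index is $[N]^2=\kappa^2/r^{N-1}$, and the even bimodules form the category $\Rep PSU_q(N)$. For $N\ge3$ the dual of $SU_q(N)$ has central property (T), by \cite{A1} for odd $N$ and by \cite{A2} in general. As shown in the proof of \cite[Theorem 8.1]{PV}, this implies property (T) for $\Rep PSU_q(N)$ and for the standard invariant.
\end{proof}

\end{document}
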